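\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\nb}{\mathbf n}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{\textbf{Eigenvalue estimates and Weyl asymptotics\\ for uniform random triangulations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
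\maketitle

\section{Introduction}

We consider the eigenvalues $0=\lambda_0<\lambda_1\le\dots$ of the operator $I-P$, where $P$ is the transition matrix of the simple random walk on a triangulation of the sphere, chosen uniformly among those with $n+2$ vertices. On a smooth closed surface, by Weyl's law, the $k$-th eigenvalue of the Laplacian is asymptotically proportional to $k$ divided by the area. For general planar graphs only one half of this survives. J.~Kelner, J.~Lee, G.~Price and S.-H.~Teng \cite{KLPT} proved that $\lambda_k\le C d_{\max}k/n$, where $d_{\max}$ is the maximal degree, while a long thin tube shows that there is no matching lower bound. For uniform random maps the known estimates carry logarithmic or larger losses. The results of J.~Lee \cite{Lee} and of E.~Gwynne and J.~Miller \cite{GM} show that the return probability on the uniform infinite planar triangulation (UIPT) is $t^{-1+o(1)}$. For mixing times of finite maps, see \cite{Leh}.

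The expected continuous counterpart is the problem $-\Delta f=\lambda\mu f$ in the plane, with $\mu$ the (singular) Liouville measure. This problem is critical: the order of the operator equals the dimension. Order sharp estimates in the critical case are due to M.~Solomyak \cite{Sol} for absolutely continuous measures, and to M.~Karuhanga, G.~Rozenblum and E.~Shargorodsky \cite{KS,RS} for Ahlfors regular ones. The Liouville measure is not Ahlfors regular, but N.~Berestycki and M.~D.~Wong \cite{BW} proved that it obeys Weyl's law. They conjectured \cite[Sect.~1.2]{BW} that the eigenvalues of a uniform triangulation also grow linearly in $k$, and they left open whether this should hold uniformly in $k$ or only for large fixed $k$.

Convergence to the continuum has been established for some other ensembles: mated-CRT maps \cite{GMS2,BG}, tree-weighted maps \cite{H,HY}, and critical FK--Ising maps, for which each rescaled eigenvalue converges \cite{OA}. These results do not include uniform triangulations. Moreover, convergence of individual eigenvalues gives no information when $k$ grows with $n$ at a prescribed rate.

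In this paper we prove the conjectured linear growth, in its uniform version, for loopless triangulations. We show that $\lambda_k\sim k/(\mathbf c n)$ in the whole range $1\ll k\ll n$, and that $\lambda_k$ has exact order $k/n$ for all $k\ge1$. In particular, the spectral gap has exact order $1/n$. (The coefficient proposed in \cite{BW} was of order $n^{-1/4}$; the correct one is of order $n^{-1}$.) We do not compute the constant $\mathbf c$.

The proof follows the two-step scheme of M.~Birman and M.~Solomyak \cite{BS}: an order sharp weighted estimate allows one to discard a small part of the weight, and the asymptotics is found for the remaining part. The estimate uses a Besicovitch covering adapted to a singular measure, as in \cite{Sol,RS}. To apply it, we draw the triangulation in the plane by the strong coupling method of E.~Gwynne, N.~Holden and X.~Sun \cite{GHS}. That method loses powers of $\log n$, and Section~\ref{geom} replaces these losses by a random weight having all moments. Section~\ref{approx} shows that the discrete energy converges to a constant multiple of the Dirichlet integral.

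\section{Setting and main results}

Let $\Mc_n$ be uniformly distributed among rooted triangulations of the sphere with $n+2$ vertices, without loops, multiple edges being allowed. It has $N=3n$ edges. For a real function $u$ on the vertices and an arbitrarily oriented edge $e=xy$, put
\[
du(e)=u(y)-u(x),\qquad \bar u(e)=\tfrac12(u(x)+u(y)),\qquad E[u]=\sum_e du(e)^2 .
\]
For a set $A$ of edges and $s>0$, let
\[
\nb(s,A)=\min\codim\Big\{\mathcal Y:\ \sum_{e\in A}\bar u(e)^2\le sE[u]\ \text{ for all } u\in\mathcal Y\Big\}.
\]
Intersecting subspaces, we get
\begin{equation}\label{sub}
\nb(s+s',A\cup A')\le \nb(s,A)+\nb(s',A').
\end{equation}
We write $\nb(s)$ when $A$ consists of all edges. Since $\sum_x\deg (x)u(x)^2=2\sum_e\bar u(e)^2+\frac12E[u]$,
\begin{equation}\label{count}
\nb(s)=\#\{k:\ 2\lambda_k/(1-\lambda_k/2)<1/s\}.
\end{equation}

We begin with an estimate, in which the set $A$ may depend on the triangulation in any way.

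\begin{thm}\label{ThEst}
The random variables
\[
\max_{\#A\le\alpha N}\ \frac{\nb(s,A)}{1+\alpha^{1/4}N/s},\qquad n\ge1,\quad s>0,\quad 0<\alpha\le1,
\]
form a tight family.
\end{thm}

The main result is Weyl's law.

\begin{thm}\label{ThAs}
There is a constant $\mathbf c\in(0,\infty)$ such that
\[
\frac{n\lambda_k(\Mc_n)}{k}\longrightarrow\frac1{\mathbf c}\quad\text{in probability}
\]
for every sequence $k=k_n$ with $k\to\infty$ and $k/n\to0$. Moreover, the random variables $\log(n\lambda_k/k)$, where $n\ge1$ and $1\le k\le n+1$, form a tight family.
\end{thm}

Let $(\Mc_\infty,o)$ be the local limit of $\Mc_n$ seen from a uniformly chosen vertex. This is the UIPT \cite{AS}, with its law biased by the inverse degree of the root. Its integrated density of states $\mathfrak N(\lambda)$ is the expected mass given to $[0,\lambda]$ by the spectral measure of $I-P$ at $o$.

\begin{cor}\label{CorU}
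One has $\mathfrak N(\lambda)\sim\mathbf c\lambda$ as $\lambda\to0$, and $\EE\,P^t(o,o)\sim\mathbf c/t$ as $t\to\infty$.
\end{cor}

Below, $c$ and $C$ denote positive constants which may change from line to line. We write $|K|$ for the area of a plane set $K$, and $\D_r=B(0,r)$.

\section{Some reductions}

This section states the known facts that we use and couples the discrete model with the continuous one. For a continuous real function $F$, put $d_F(s,t)=F(s)+F(t)-2\min_{[s,t]}F$. This is the distance in the tree coded by $F$.

\medskip\noindent\textbf{Observation 1:} The encoding \cite[Sect.~2]{BHS}. A word in the three letters $(1,0)$, $(0,1)$, $(-1,-1)$ defines a walk $S=(S^1,S^2)$, which we interpolate linearly. For each integer time $i$ take an edge $e_i$ with a left and a right end. Glue the left ends of $e_i,e_j$ if $d_{S^1}(i,j)=0$, and their right ends if $d_{S^2}(i,j)=0$. If the $i$-th letter is $(-1,-1)$, let $i_a$ be the last integer before $i$ with $S^a(i_a)=S^a(i)$. If $i_1<i_2$, glue the right end of $e_{i-1}$ to the left end of $e_i$; otherwise glue the left end of $e_{i-1}$ to the right end of $e_i$. Consecutive edges thus always share a vertex.

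A uniform walk of $N$ steps from $0$ to $0$ in the closed quadrant produces $\Mc_n$, with root $e_0=e_N$. Each rooted triangulation comes from $2^n$ walks. A bi-infinite word with independent uniform letters produces the UIPT, where the degrees of the ends of $e_0$ have exponential tails \cite[Sect.~4]{AS}.

Given the subword on $(p,q]$, we call a vertex \emph{inner} if all its edges are among $e_{p+1},\dots,e_{q-1}$. The subword determines the inner vertices and their edges. Indeed, at a letter $(-1,-1)$ affecting such a vertex, one of $i_1,i_2$ is at least $p$, so their order is known.

\medskip\noindent\textbf{Observation 2:} Removing the conditioning. Fix $\theta\in(0,\frac12)$. The subword on $[\theta N,(1-\theta)N]$ of the encoding of $\Mc_n$ has density at most $C(\theta)$ with respect to independent uniform letters. Indeed, by Kreweras' formula an excursion of length $N$ has probability of order $N^{-5/2}$. The walk and its reversal stay in the quadrant for $m$ steps with probability $O(m^{-3/4})$, see \cite{DeW}. Applying the local limit bound to the last $m/2$ steps, we see that they stay there and end at a given point with probability $O(m^{-7/4})$. With $m\approx\theta N$, the density is therefore at most $Cm^{-3/4}m^{-7/4}N^{5/2}$. We also use that the rescaled walk converges to the Brownian excursion in the quadrant \cite{DuW,BHS}.

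\medskip\noindent\textbf{Observation 3:} The continuous model. Let $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Let $h$ be the $\gamma$-quantum cone in the circle average embedding; on $\D_1$ it is a whole-plane Gaussian free field minus $\gamma\log|\cdot|$. Let $\mu$ be its Liouville measure. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_6$, parametrized by $\mu$, with $\eta(0)=0$, and let $Z=(Z^1,Z^2)$ be its boundary length process. We use the following facts.

\begin{itemize}
\item[(Q1)] Suitably normalized, $Z$ is a two-sided Brownian motion with the covariance of $S$. Together with an independent uniform rotation it determines $(h,\eta)$. Its increments on an interval $I$ determine the curve-decorated surface $\eta(I)$ up to conformal equivalence. Conversely, they are determined by the field and the curve near $\eta(I)$. The relation $\eta(s)=\eta(t)$ is generated by $d_{Z^a}(s,t)=0$, $a=1,2$. Up to similarities of the plane, the law of $(h,\eta)$ is invariant under shifts and dilations of time. See \cite[Theorems~1.9, 1.11, Sect.~8.2]{DMS} and \cite[Sect.~2.5]{AG}.

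\item[(Q2)] The law of the unparametrized curve is invariant under translations, rotations and dilations, and a fixed point is a.s.\ visited once. The excursion of $\eta$ through $z$ in $B(z,r)$ is determined by the restriction to $B(z,2r)$ of a second, independent, free field. See \cite[Sect.~2]{GMS}.

\item[(Q3)] For $T\ge2$, outside probability $CT^{-c}$ the following hold: $\eta^{-1}(\D_1)\subset[-T,T]$; the excursion of $\eta$ through $0$ in $\D_1$ covers $\D_{1/T}$; and $r^C\le\mu(B(z,r))\le r^c$ for all $z\in\D_{3/4}$, $r\le1/T$. For each $\delta>0$, outside probability $C_\delta/T$, every segment of $\eta$ in $\D_1$ of diameter $r\le1/T$ contains a disc of radius $r^{1+\delta}$. These bounds come from \cite[Prop.~6.2]{HS}, \cite[Prop.~3.4, Remark~3.9]{GHM} and the standard moment estimates for $\mu$.

\item[(Q4)] The Brownian excursion of duration one in the quadrant encodes a sphere with a continuous space-filling loop $\eta^\circ$, and $\eta^\circ(t)\ne\eta^\circ(0)$ for $0<t<1$. This sphere arises by conditioning the cone, and $\eta^\circ([\theta,1-\theta])$ is recovered from the increments by the same rule as in (Q1). See \cite{MS}.
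\end{itemize}

By (Q2), the boundary of $\eta(I)$ has zero area and zero $\mu$-measure, and the interior of $\eta(I)$ is visited only at interior times of $I$. By (Q3), outside probability $Ct^c$, all segments of duration $t$ meeting $\D_{2/3}$ have diameter between $t^C$ and $t^c$.

\medskip
We now construct the coupling. Take a random system of nested partitions of $\mathbb R$ into intervals of length $1,2,4,\dots$, called \emph{blocks}, with a translation invariant law and independent of $(h,\eta)$. Each unit block will carry one letter. We number the unit blocks by integers and identify $i$ with the right endpoint of the $i$-th one. For a block $J$ of length $|J|$, let $S(J)$ and $Z(J)$ be the increments over $J$, and put
\[
\delta_J=S(J)-Z(J),\qquad \zeta_J=|J|^{-1/2}\osc_JZ .
\]

\begin{lem}\label{coupling}
There is a map $\Phi(x,Z|_J)$, depending on $Z$ only through its bridge on $J$, which for each attainable $x$ yields a uniform word on $J$ with $S(J)=x$. This word satisfies
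\begin{equation}\label{rec}
|\delta_{I'}|\le\tfrac23|\delta_I|+C(1+\zeta_I^2)\quad\text{if } |\delta_I|\le c|I|,
\end{equation}
for all blocks $I\subset J$ and both halves $I'$ of $I$. There is a translation invariant coupling in which the letters are independent and uniform given the blocks, and the word on every block $J$ is $\Phi(S(J),Z|_J)$.
\end{lem}

\begin{proof}
We use the dyadic scheme of \cite{KMT}. Given $S(I)$, the numbers of the three letters in the left half $I'$ are multivariate hypergeometric. Sample two of them successively, by quantile transforms of independent standard normal variables $\xi=(\xi_1,\xi_2)$. If $X$ is hypergeometric, with marked and sampled fractions in $[\frac15,\frac45]$, the quantile transform satisfies $|X-\EE X-\xi_i\sqrt{\operatorname{Var}X}|\le C(1+\xi_i^2)$, see \cite{KMT,CL}. This applies at both stages when $|S(I)|\le c|I|$ and $|\xi|\le c|I|^{1/2}$. Expanding the two conditional means and variances about $S(I)=0$, $\xi=0$, we obtain
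\[
S(I')-\tfrac12S(I)=|I|^{1/2}B\xi+O\big(1+|\xi|^2+|S(I)|^2/|I|\big)
\]
with a constant invertible matrix $B$. In the remaining range this relation is trivial.

Since the covariances agree, we may define $\xi$ by $|I|^{1/2}B\xi=Z(I')-\frac12Z(I)$. These vectors are independent for different blocks, so the recursion defines $\Phi$. For both halves, $|\delta_{I'}-\frac12\delta_I|\le C(1+\zeta_I^2+|\delta_I|^2/|I|)$, which gives \eqref{rec}.

Finally, start the recursion from independent values of $S(J)$ on the blocks of length $2^m$, and take a subsequential limit in law as $m\to\infty$. The relations involving $\Phi$ persist, because the letters are discrete and the joint law of $Z$ and the blocks is fixed.
\end{proof}

The rotation in (Q1) is taken independent of this coupling. Let $|J|=T$ be large and $L=\log T$. We call $J$ \emph{regular} if
\begin{itemize}
\item[(R1)] $\osc_IZ\le L|I|^{1/2}$ for all intervals $I\subset J$ of length $|I|\ge1$;
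\item[(R2)] for $t\in J$ and $a=1,2$, the set $\{s\in J:d_{Z^a}(s,t)\le L^4\}$ meets at most $L^{11}$ unit blocks;
\item[(R3)] for all attainable $x$ with $|x-Z(J)|\le L^3$, the gluings determined by the word $\Phi(x,Z|_J)$ never join more than $L^5$ ends into one vertex.
\end{itemize}
This is a property of $Z|_J$ alone.

\begin{lem}\label{regular}
A block is regular outside probability $Ce^{-cL^2}$. If $J$ and all its ancestors $J_1\subset J_2\subset\dots$ are regular, then
\begin{equation}\label{disc}
|\delta_J|\le C\sum_{m\ge1}(2/3)^m(1+\zeta_{J_m}^2)\le CL^2 .
\end{equation}
If \textup{(R1)} holds and $|x-Z(J)|\le CL^2$, then the walk of $\Phi(x,Z|_J)$ satisfies $\osc_J(S-Z)\le CL^3$.
\end{lem}

\begin{proof}
Condition (R1) is a Gaussian estimate. For (R2) it is enough to treat integer $t$ and radius $2L^4$. From each time of the set, moving away from $t$, the coordinate $Z^a$ drops by $5L^4$ within time $L^8$ with probability at least $c$. After such a drop the set has no further points. So, outside probability $e^{-cL^2}$, there are at most $L^2$ attempts on each side of $t$.

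For (R3) we may assume $|x|\le2L\sqrt T$. Then $\PP(S(J)=x)\ge e^{-CL^2}$ by Stirling's formula. Summing over $x$, we bound the probability of failure by $e^{CL^2}$ times the same probability for a uniform word, and the latter is at most $CTe^{-cL^5}$.

Almost surely $|\delta_{J_m}|\le|J_m|^{0.55}$ for all large $m$. Since $2/3<2^{-0.55}$, \eqref{rec} propagates this bound down to $J$. We may therefore iterate \eqref{rec}, which gives \eqref{disc}. Inside $J$, induction gives $|\delta_I|\le CL^2$ for all blocks with $|I|\ge L^3$. Every subinterval of $J$ is a union of $O(L)$ such blocks and two pieces of length $O(L^3)$. This gives the last claim.
\end{proof}

By the configuration of \emph{mesh} $\ve$ we mean this construction applied to $\ve^{-1/2}Z(\ve\,\cdot)$. A block of $T$ letters then has duration $\ve T$, and $\eta(J)$ denotes the segment traced during it. Quantities such as $S(J)$, $Z(J)$ and $|J|$ are still measured in letters.

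\section{Geometry considerations}\label{geom}

Let $\ve\le1$. The \emph{cell} $H_i$ is the image under $\eta$ of the $i$-th unit block. To a function $u$ on the vertices we associate the function $U$ equal to $\bar u(e_i)$ on $H_i$, with any choice at common points of cells. Thus $\int_{H_i}U^2d\mu=\ve\,\bar u(e_i)^2$.

\subsection{Points typical for the Lebesgue measure}

The energy of a smooth function is carried by cells that are typical for the Lebesgue measure, and these form a vanishing fraction of all cells. We reach them by stopping the circle average process; compare \cite{GMS}. Let $\Pb$ be the product of $\PP$ and the Lebesgue measure in $z\in\D_{1/2}$.

The \emph{magnification} $X(z,r,m)$ consists of three objects: the field $h(z+r\,\cdot)+Q\log r-\gamma^{-1}\log m$ on $\D_{1/2}$; the unparametrized curve $(\eta-z)/r$; and the system of blocks, seen from the time of the visit to $z$, with durations divided by $m$. Let $X^\flat$ be $X(\frac14,\frac18,1)$ at mesh $\ve/m$.

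\begin{lem}\label{zoom}
Let $M\ge2$ and $m\le M^{-C_0}$, with $C_0$ a large constant. Outside a set of $\Pb$-measure $CM^{-c}$ one can choose $r=r(h,z)$ so that
\[
\Pb\big(X(z,r,m)\in\mathcal B\big)\le C\,\PP(X^\flat\in\mathcal B)^c\quad\text{for all events }\mathcal B .
\]
\end{lem}

\begin{proof}
Suppose that each of two fields in a disc is a zero boundary free field plus an independent Gaussian harmonic function. On a smaller concentric disc their laws satisfy $\PP_1(\mathcal B)\le C\PP_2(\mathcal B)^c$, with constants depending only on local bounds for the means and variances. Indeed, given harmonic parts bounded by $R$ on an intermediate disc, the Cameron--Martin formula gives $\PP_1(\mathcal B)\le e^{CR^2}\PP_2(\mathcal B)^{1/2}$, and we take $R^2=c\log(1/\PP_2(\mathcal B))$. By Jensen's inequality, the event may also involve independent data having the same law in both cases. The curve and the blocks are such data.

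Discard $|z|<1/M$. By the above comparison in $B(z,\frac14)$, we may take $h+\gamma\log|\cdot|$ to be a whole-plane field normalized on $\partial B(z,1)$. Its circle averages $g(\rho)$ about $z$ form a Brownian motion in $\log(1/\rho)$, independent of the scale invariant lateral part. Let $r$ be the largest $\rho\le1/(4M)$ with
\[
g(\rho)+Q\log\rho-\gamma\log|z|=\gamma^{-1}\log m .
\]
At $\rho=1/(4M)$ the left side is the larger one, outside probability $CM^{-c}$. By the strong Markov property, the magnified field on $\D_1$ is a normalized whole-plane field minus the bounded harmonic function $\gamma\log|1+r\,\cdot/z|$. A second comparison finishes the proof.
\end{proof}

Let $J_T(z)$ be the block of $T$ letters during which $z$ is visited.

\begin{lem}\label{typical}
There is $c_0>0$ such that the following holds, with $J=J_T(z)$ and $d=\diam\eta(J)$.

\textup{(a)} $\Pb(Z|_J\in\mathcal A)\le Cq^c$ for every set $\mathcal A$ of paths of Wiener measure $q$.

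\textup{(b)} Let $T\le\ve^{-1/2}$ and $2\le R\le T^{c_0}$. Outside $\Pb$-measure $CR^{-c}$, one has $B(z,d/R)\subset\eta(J)$, and all cells of $J$ have diameter at most $T^{-2c_0}d$. Outside $\Pb$-measure $C_\delta T^{-c}$, all cells of $J$ satisfy $(\diam H)^2\le T^\delta|H|$; here $c$ does not depend on $\delta$. The same holds for $z=0$ under $\PP$, without the restriction $T\le\ve^{-1/2}$.
\end{lem}

\begin{proof}
(a) Let $M$ be a small power of $1/q$, and let $m=M\ve T$. If $m>M^{-C_0}$, use (Q3) and a union bound over the $O(M^{C_0+2})$ blocks meeting the time interval $[-M,M]$. Otherwise apply Lemma~\ref{zoom}. The magnified block has duration $1/M$. In $X^\flat$ it stays in $\D_{1/2}$ outside probability $CM^{-c}$, and we use a union bound over $O(M^2)$ blocks.

(b) Let $M$ be a small power of $R$, and let $m=M\ve T\le M/T$. By Lemma~\ref{zoom} we may argue in $X^\flat$. Outside probability $CM^{-c}$ the block stays in $\D_{1/4}$, and its parts before and after the visit to the centre last at least $M^{-2}$. By (Q3) both parts then leave $\D_{M^{-C}}$, and so the block covers $\D_{M^{-C-1}}$. Its cells have duration $1/(MT)$. By (Q3) their diameters lie between $T^{-C}$ and $T^{-c}$, and a cell of diameter $r$ contains a disc of radius $r^{1+\delta}$. This proves the claims; for the last one take $R=T^{c_0}$ and rename $\delta$. For $z=0$, scale invariance replaces Lemma~\ref{zoom}.
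\end{proof}

\subsection{A covering associated with the edges}

Let $G$ be the graph on $\mathbb Z$ in which $i,j$ are adjacent if $d_{Z^a}(s,t)=0$ for some $a$ and some times $s,t$ in the unit blocks $i,j$. Adjacent cells intersect. By (Q1), the cells meeting a given straight segment form a $G$-connected set.

A \emph{link} is a triple $(i,j,a)$, $i<j$, for which either the above condition holds or $d_{S^a}(i,j)=0$. Given a link, let $\varrho=1+\osc_{[i-1,j]}(S-Z)$. Let $\Lambda(i,j,a)$ be the set of $k\in[i,j]$ whose unit block contains a time $t$ with $d_{Z^a}(i,t)\le4\varrho$. This set has two properties.
\begin{itemize}
\item It is $G$-connected, since along with $t$ it accounts for the tree geodesic from $i$ to $t$.
\item The edges $e_k$, $k\in\Lambda$, contain a connected set including $e_i$ and $e_j$. Indeed, $|d_{S^a}-d_{Z^a}|\le2(\varrho-1)$ on $[i-1,j]$, so $d_{S^a}(i,j)\le2\varrho$. Hence all integers of $[i,j]$ on the geodesic from $i$ to $j$ in the tree of $S^a$ belong to $\Lambda$. Two successive ones are consecutive or at $d_{S^a}$-distance zero, so their edges share a vertex.
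\end{itemize}

Let $\Nc(k)$ be the union of all sets $\Lambda$ containing $k$. For an edge $e$, let $K_e$ be the union of the cells $H_l$, where $l\in\Nc(k)$ and $e_k$ runs over the edges having a vertex in common with $e$, including $e$ itself. Since gluings are made along links, these cells form a $G$-connected set. Put
\[
r_e=\diam K_e,\qquad \omega=\sum_e\frac{r_e^2}{|K_e|}\,\mathbf 1_{K_e}.
\]

We call $k$ \emph{$T$-good} if every block $J\ni k$ with $|J|\ge T$ is regular, and the $G$-distance from $k$ to the complement of $J$ exceeds $\log^{30}|J|$.

\begin{lem}\label{good}
Let $k$ be $T$-good, with $T$ large. Let $J_0\ni k$ be the block of $T$ letters and $L=\log T$. Then $H_k$ is a cell of at most $L^{17}$ sets $K_e$, and each of these consists of at most $L^{17}$ cells, all belonging to $J_0$.
\end{lem}

\begin{proof}
For links inside a block $J\supset J_0$, Lemma~\ref{regular} gives $\varrho\le C\log^3|J|$. By (R1) and (R2), the sets $\Lambda$ of such links through a given index have together at most $2\log^{11}|J|$ elements.

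Let $d_G(k,k')\le L^{30}/2$ and $k'\in\Lambda$. We claim that the corresponding link lies in $J_0$. If not, let $J$ be the smallest block containing both $J_0$ and the link, and let $J'\supset J_0$ be a half of $J$. The connected set $\Lambda$ leaves $J'$. So $k$ is within distance $L^{30}/2+2\log^{11}|J|<\log^{30}|J'|$ of the complement of $J'$, a contradiction. Hence $\#\Nc(k')\le2L^{11}$.

Now let $d_G(k,k')\le L^{20}$, and suppose that an end of $e_{k'}$ has degree above $L^5$. Follow the gluings from this end until more than $L^5$ ends are collected. Each gluing is made along a link, and the times $i_1,i_2$ deciding a gluing at $i$ are linked to $i$. All indices met are within distance $L^{21}$ of $k$, so the word on $J_0$ determines these gluings. In view of \eqref{disc}, this contradicts (R3). It remains to note that $2L^5\cdot2L^{11}\le L^{17}$.
\end{proof}

\begin{prop}\label{cover}
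\textup{(i)} For any $z,z'$ one has $U(z)-U(z')=\sum_e\vartheta_{z,z'}(e)\,du(e)$, where the coefficients do not depend on $u$, satisfy $|\vartheta_{z,z'}|\le1$, and vanish unless $K_e$ meets $[z,z']$. The oscillation of $U$ over the cells of $K_e$ is at most $\sum|du(e')|$, summed over those $e'$ for which $K_{e'}$ and $K_e$ have a common cell.

\textup{(ii)} $\EE\int_{\D_{1/2}}\omega^p\le C_p$ for every $p<\infty$, uniformly in $\ve\le1$.

\textup{(iii)} Outside probability $C\ve^c$, every $K_e$ meeting $\D_{1/2}$ has $r_e\le\ve^c$ and consists of at most $\log^C(1/\ve)$ cells, each of which lies in at most $\log^C(1/\ve)$ sets $K_{e'}$.

\textup{(iv)} Fix $R\ge2$, take $T$ large and then $\ve$ small, and let $d=\diam\eta(J_T(z))$. Outside $\Pb$-measure $CR^{-c}$, one has $B(z,d/R)\subset\eta(J_T(z))$, and $r_e\le d/(100R)$ whenever $K_e$ meets $B(z,d/(2R))$.
\end{prop}

\begin{proof}
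(i) Take a $G$-connected family of cells. For adjacent members $i,j$, the edges $e_i,e_j$ are joined by edges $e_k$ with $k\in\Lambda(i,j,a)$, and each such $K_{e_k}$ has $H_i$ as a cell. Together these edges form a connected set. The difference of two values of $\bar u$ on it is the average of two sums of $\pm du$ along simple paths. Apply this to the cells meeting $[z,z']$, and to the cells of $K_e$.

(ii), (iii) Call $k$ \emph{$T$-bad} if it is not $T$-good, or if its block of $T$ letters contains a cell with $(\diam H)^2>T^\delta|H|$. On the first event of Lemma~\ref{typical}(b), the cells meeting $B(z,d/(2R))$ are at $G$-distance at least $T^{c_0}/2$ from the complement of $J$. Summing over dyadic scales, we see that the index of time $0$ is $T$-bad with probability at most $C_\delta T^{-c}$. By stationarity, (Q3) and a union bound,
\begin{equation}\label{allgood}
\PP(\text{some cell meeting $\D_1$ is $T$-bad})\le C_\delta T^{-c}\qquad\text{for } T\ge\ve^{-C}.
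\end{equation}
With Lemma~\ref{good}, this gives (iii).

For $T\le\ve^{-1/2}$, the cell of $z$ is $T$-bad on a set of $\Pb$-measure at most $C_\delta T^{-c}$. Indeed, regularity at all scales follows from Lemmas~\ref{regular} and \ref{typical}(a). The distance condition follows from Lemma~\ref{typical}(b) at scales up to $\ve^{-1/2}$, and from \eqref{allgood} at scales above $\ve^{-C}$. In between, the distance is at least that at scale $\ve^{-1/2}$, which is a power of $1/\ve$.

If the cell of $z$ is not $T$-bad, Lemma~\ref{good} gives $\omega(z)\le T^\delta\log^{51}T$. For intermediate values of $T$ we use \eqref{allgood} with a fixed power of $T$. Renaming $\delta$, we obtain $\Pb(\omega>T^\delta)\le C_\delta T^{-c}$ for all $T\ge2$ and $\delta>0$, with $c$ independent of $\delta$. This proves (ii).

(iv) The last argument also works if the exponent $30$ in the definition of goodness is replaced by any larger one. So assume that the cell of $z$ is $T$-good with a large exponent, and that the first event of Lemma~\ref{typical}(b) occurs. A cell meeting $B(z,d/(2R))$ is within $G$-distance $T$ of the cell of $z$, and at distance at least $T^{c_0}/2$ from the complement of $J_T(z)$. Hence it is $T$-good: use the second bound for blocks with $\log^{30}|J|<T^{c_0}/2$, and the first one for larger blocks. By Lemma~\ref{good}, $r_e\le T^{-2c_0}d\log^{17}T$.
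\end{proof}

By scale invariance, the resulting tightness statements hold on every fixed disc in place of $\D_{1/2}$.

\section{Estimates}

\subsection{A local inequality}

Let $D$ be a disc or a square, and let $U_D$ be the Lebesgue mean of $U$ over $D$. Denote by $\Ec_D$ the set of edges with $K_e\cap D\ne\varnothing$, and by $D^*$ the union of these $K_e$. Let $b(D)$ be the number of $e\in\Ec_D$ with $r_e>\diam D$.

\begin{lem}\label{local}
For $z\in D$ one has $U(z)-U_D=\sum_{e\in\Ec_D}\vartheta_z(e)\,du(e)$. For every $p>2$, the kernel $\Gamma_D(z,z')=\sum_e\vartheta_z(e)\vartheta_{z'}(e)$ and the number $b(D)$ satisfy
\[
|\Gamma_D(z,z')|\le C_p\|\omega\|_{L^p(D^*)}|z-z'|^{-2/p},\qquad b(D)\le C_p\|\omega\|_{L^p(D^*)}(\diam D)^{-2/p}.
\]
\end{lem}

\begin{proof}
Average Proposition~\ref{cover}(i) over $z'\in D$. Considering the angle under which $K_e$ is seen from $z$, we get
\[
|\vartheta_z(e)|\le\frac{Cr_e}{r_e+\dist(z,K_e)}\le\frac{Cr_e}{|w-z|}\qquad\text{for all } w\in K_e .
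\]
Averaging over $w\in K_e$ and summing over $e$ gives
\[
|\Gamma_D(z,z')|\le C\int_{D^*}\frac{\omega(w)\,dw}{|w-z|\,|w-z'|}.
\]
In the same way, $b(D)\le C\int_{D^*}\omega(w)(\diam D+\dist(w,D))^{-2}dw$. Both claims follow from H\"older's inequality.
\end{proof}

For a finite measure $\pi$ on $D$, the operator $\Theta:\ell^2(\Ec_D)\to L^2(\pi)$ with kernel $\vartheta_z(e)$ satisfies $\Theta\Theta^*=\Gamma_D$. Hence the number of its singular values exceeding $\sqrt t$ is at most $t^{-2}\iint\Gamma_D^2\,d\pi\,d\pi$, and
\begin{equation}\label{poinc}
\int_D|U-U_D|^2d\pi\le\Big(\iint\Gamma_D^2\,d\pi\,d\pi\Big)^{1/2}\sum_{e\in\Ec_D}du(e)^2 .
\end{equation}

\subsection{Discs of prescribed mass}

The quantity $W(D)=1+b(D)+\mu(D)^{-2}\iint_{D\times D}\Gamma_D^4\,d\mu\,d\mu$ is invariant under similarities and dilations of time. Let $W_m(z)$ be its supremum over all discs $D\ni z$ with $\mu(D)=m$.

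\begin{lem}\label{moment}
$\EE\,W_m(\eta(t))\le C$ for all $t\in\mathbb R$ and $m\ge\ve$.
\end{lem}

\begin{proof}
By stationarity let $t=0$. Given $T\ge2$, we rescale so that $m=1/T$; then $\ve\le1/T$. By (Q3) and Proposition~\ref{cover}, there is $\beta>0$ such that the following hold outside probability $C_pT^{-c}$. All discs in question have radius at least $T^{-C}$ and satisfy $D^*\subset\D_{1/2}$, and
\[
\int_{\D_{1/2}}\omega^p\le T,\qquad\iint_{\D_{1/2}\times\D_{1/2}}|z-z'|^{-\beta}d\mu\,d\mu\le T^C .
\]
For large $p$, Lemma~\ref{local} and Jensen's inequality then give $W_m(0)\le C_pT^{C/p}$. The exponents $c$ and $C$ do not depend on $p$, so the expectation is bounded if $p$ is large enough.
\end{proof}

\subsection{Eigenvalue estimates}

\begin{prop}\label{estimate}
Let $\ve=1/N$, and fix a compact interval $I$ and $\delta>0$. Define $\nb(s,A)$ in the infinite map, keeping in $E[u]$ only the edges whose sets $K_e$ lie in the $\delta$-neighbourhood of $\eta(I)$. Take the maximum of $\nb(s,A)/(1+\alpha^{1/4}N/s)$ over all sets $A$ of at most $\alpha N$ edges with cells in $\eta(I)$. This maximum is tight as $N\to\infty$, uniformly in $s>0$ and $\alpha\in(0,1]$.
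\end{prop}

\begin{proof}
Since $\nb(s,A)\le\#A$, we may assume $s\ge\alpha^{1/4}$. Let $k=\max(k_0,\lceil\alpha^{1/4}N/s\rceil)\le N$. The measure $\mu$ charges no circle, because four points sampled from it have an absolutely continuous joint law. So each point of $\eta(I)$ is the centre of a disc of mass $1/k$. We fix $k_0$ so large that, with high probability, all these discs have radius below $\delta/2$. By Besicovitch's theorem, a subfamily $(D_j)$ of bounded multiplicity covers $\eta(I)$. Then
\[
\sum_jW(D_j)\le Ck\int_{\bigcup D_j}W_{1/k}\,d\mu=:kY .
\]
The variable $Y$ is tight by Lemma~\ref{moment}, since $\bigcup D_j\subset\eta([-R,R])$ with high probability if $R$ is large.

Let $\hat A$ be the union of the cells of $A$, so that $\mu(\hat A)\le\alpha$, and let $t>0$. For each $j$ we impose three kinds of linear conditions on $u$:
\begin{itemize}
\item $U_{D_j}=0$;
\item $du(e)=0$ for all $e\in\Ec_{D_j}$ with $r_e>\diam D_j$;
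\item $du$ is orthogonal to the singular vectors of $\Theta:\ell^2(\Ec_{D_j})\to L^2(\hat A\cap D_j,\mu)$ with singular values above $\sqrt t$.
\end{itemize}
There are at most $kY$ conditions of the first two kinds. By two applications of the Cauchy--Schwarz inequality, the number of the remaining ones is at most
\[
t^{-2}k^{-1}\sum_j\mu(\hat A\cap D_j)\,W(D_j)^{1/2}\le Ct^{-2}k^{-1}(\alpha Y)^{1/2}.
\]

If $du(e)\ne0$ and $e\in\Ec_{D_j}$, then $r_e\le\diam D_j$. So $D_j$ occupies a fixed fraction of a disc of radius $2r_e$ centred in $K_e$. For a given $e$ this can happen for boundedly many $j$ only. Therefore
\[
\frac1N\sum_{e\in A}\bar u(e)^2\le\sum_j\int_{\hat A\cap D_j}U^2d\mu\le t\sum_j\sum_{e\in\Ec_{D_j}}du(e)^2\le CtE[u].
\]
With $t=s/(CN)$, the total number of conditions is at most $C(Y+Y^{1/2})k$.
\end{proof}

\section{Approximation of the energy}\label{approx}

Consider configurations of meshes $\ve_j\to0$ on one probability space. We call the sequence \emph{convergent} if a.s.\ $(\eta_j,Z_j)\to(\eta,Z)$ locally uniformly and, for every disc $B$:
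\begin{itemize}
\item the sets $\eta_j^{-1}(B)$ are uniformly bounded;
\item $\sup_j\sup_{z\in B,\,r\le1}r^{-c}\mu_j(B(z,r))<\infty$;
\item $\omega_j$ converges weakly in every $L^p(B)$, $p<\infty$, to a function $\omega_\infty$;
\item the conclusion of Proposition~\ref{cover}(iii) holds on $B$ for large $j$.
\end{itemize}
By the theorems of Prokhorov and Skorokhod, every sequence has a subsequence with a convergent realization. Countably many further tight variables can be made to converge as well.

Choose a point $z_e$ in the cell of each edge $e$, and for each vertex $x$ let $z_x=z_e$ for one of its edges. A Lipschitz function $f$ on the plane defines the function $f(z_x)$ on the vertices, with $|df(e)|\le\operatorname{Lip}(f)r_e$. Uniform convergence $u_j\to f$ refers to these values. Put $\nu[u]=\sum_edu(e)^2\delta_{z_e}$, and note that $\sum_er_e^2\delta_{z_e}$ converges vaguely to $\omega_\infty dz$.

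\begin{prop}\label{homog}
There is a constant $\sigma\in(0,\infty)$ such that every sequence $\ve_j\to0$ has a subsequence with a convergent realization for which a.s., for all bounded open sets $O$, the following holds.

\textup{(a)} If $U_j\to u$ in $L^1_{\rm loc}(O)$, possibly along a further subsequence, then $\sigma\int_O|\nabla u|^2\le\liminf\nu[u_j](O)$.

\textup{(b)} For every $f\in C_c^\infty(O)$ there are functions $u_j$, vanishing outside a compact subset of $O$, such that $u_j\to f$ uniformly and $E[u_j]\to\sigma\int|\nabla f|^2$.

The same is true for laws having uniformly bounded densities with respect to the stationary ones.
\end{prop}

We first prove two deterministic lemmas on convergent sequences.

\begin{lem}\label{compact}
Let $O$ be connected, and let the measures $\nu[u_j]$ be bounded on $O$, with vague limit $\nu$. After subtraction of constants, a subsequence of $U_j$ converges in $L^1_{\rm loc}(O)$. Any limit $u$ belongs to $W^{1,1}_{\rm loc}(O)$, and for compact $K\subset O$
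\begin{equation}\label{BV}
\int_K|\nabla u|\le C\nu(K)^{1/2}\Big(\int_K\omega_\infty\Big)^{1/2}.
\end{equation}
If $u\in H^1_{\rm loc}(O)$, then $\int\varphi U_j^2d\mu_j\to\int\varphi u^2d\mu$ for all $\varphi\in C_c(O)$.
\end{lem}

\begin{proof}
By Proposition~\ref{cover}(i),
\[
\int_K|U_j(z+y)-U_j(z)|\,dz\le C\sum|du_j(e)|\,r_e(|y|+r_e),
\]
where the sum is over the edges with $\dist(K_e,K)\le|y|$. Together with \eqref{poinc} for the Lebesgue measure, this gives compactness. By the Cauchy--Schwarz inequality it also gives \eqref{BV} for the distributional gradient, which is therefore absolutely continuous.

Divide the plane into squares $D$ of side $\rho$ with $\mu$-null boundaries. By \eqref{poinc}, Lemma~\ref{local} with large $p$, and the bound on $\mu_j$, we have $\int_D|U_j-(U_j)_D|^2d\mu_j\le C\rho^c\nu[u_j](2D)$ for large $j$. For $u\in H^1$, the same inequality with the Dirichlet integral follows in the same way from $|u(z)-u_D|\le C\int_D|\nabla u(w)|\,|z-w|^{-1}dw$. It defines the trace of $u$ in $L^2(\mu)$ and shows that the trace operator is compact. The means over squares converge, and $\mu_j\to\mu$ vaguely. Letting $\rho\to0$ proves the last claim.
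\end{proof}

For Lipschitz functions $f$ and $\varphi\ge0$, the truncation $v=\med(f-\varphi,\,u,\,f+\varphi)$ by the pointwise median satisfies
\begin{equation}\label{trunc}
|dv(e)|\le\max\big(|du(e)|,\ (\operatorname{Lip}f+\operatorname{Lip}\varphi)\,r_e\big).
\end{equation}

\begin{lem}\label{glue}
Let $O_1,\dots,O_q$ be disjoint open subsets of a compact set $K$, and let $f$ be Lipschitz. Suppose that $u_j^i\to f$ locally uniformly in $O_i$, and that $\limsup_j\nu[u_j^i](K')\le a_i$ for all compact $K'\subset O_i$. Then there are functions $u_j$, equal to $f$ outside $\bigcup O_i$ and converging to $f$ uniformly, with
\[
\limsup\nu[u_j](K)\le\sum_ia_i+(1+\operatorname{Lip}f)^2\int_{K\setminus\bigcup O_i}\omega_\infty .
\]
\end{lem}

\begin{proof}
Truncate $u_j^i$ with $\varphi=(\dist(\cdot,O_i^c)-\rho)_+$. For large $j$ this changes nothing at distance more than $2\rho$ from $O_i^c$. Use \eqref{trunc} on the remaining edges, and let $\rho\to0$ slowly.
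\end{proof}

\begin{proof}[Proof of Proposition~\ref{homog}]
By scale invariance we may assume that the numbers $1/\ve_j$ are powers of two. In this proof, $I$ denotes a block of duration $2^{-m}$, $m\ge0$. Such blocks are the standard dyadic intervals shifted by a uniform variable $\vartheta\in[0,1]$. As in stochastic homogenization by $\Gamma$-convergence \cite{DM}, we study minimal energies as set functions.

\emph{Step 1: a limit defined by the word.} Let $g$ run over a countable dense subset of $C(I)$, and $\delta$ over the positive rationals. Consider functions $u$ on the inner vertices of $I$ such that $|u(x)-g(t)|\le\delta$ for all times $t$ of all edges at $x$. Let $F_j(I,g,\delta)\in[0,\infty]$ be their least energy, counted over edges with two inner ends. This number depends only on the word on $I$. Choose the subsequence so that $\vartheta_j\to\vartheta$ and all $F_j$ converge to limits $F$, and put
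\[
\Fc(I,f)=\sup\{F(I,g,\delta):\ \|f-g\|_\infty<\delta\}.
\]

For large $j$, the edges with $z_e$ in a compact subset of $\inte\eta(I)$ have inner ends. Also, all edges of $I$ lie in any given neighbourhood of $\eta(I)$. Since $|\partial\eta(I)|=0$, Lemma~\ref{glue} gives, for Lipschitz $f$,
\begin{align}
\Fc(I,f\circ\eta)&\le\liminf\nu[u_j](\inte\eta(I))&&\text{whenever } u_j\to f\text{ uniformly},\label{lo}\\
\Fc(I,f\circ\eta)&\ge\limsup\nu[u_j](\eta(I))&&\text{for some } u_j\to f\text{ uniformly}.\label{up}
\end{align}
By the same lemma, $\Fc(I,f\circ\eta)$ is additive under the division of $I$ into halves. It is at most $\operatorname{Lip}(f)^2\int_{\eta(I)}\omega_\infty$. Fix a unit vector $\xi$, and let $I_m(z)$ be the block of duration $2^{-m}$ during which $z$ is visited. By the martingale convergence theorem,
\[
\Fc(I,\xi\cdot\eta)=\int_{\eta(I)}a(z)\,dz,\qquad a(z)=\lim_{m\to\infty}a_m(z),\quad a_m(z)=\frac{\Fc(I_m(z),\xi\cdot\eta)}{|\eta(I_m(z))|}.
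\]

\emph{Step 2: the density $a$ is constant.} By Lemma~\ref{regular}, the increments of $Z_j$ on $I$ are within $o(1)$ of the rescaled walk on $I$. Words on different blocks are independent. Hence the pairs $\big(Z|_I,(F(I',\cdot,\cdot))_{I'\subset I}\big)$, for $I$ of a given duration, are independent, identically distributed, and independent of $\vartheta$ and of the rotation in (Q1).

It follows that $a(z)$ and $a(z')$ are conditionally independent given $(h,\eta,\vartheta)$, for a.e.\ pair $z,z'$. So $\int_B\arctan a$ has conditional variance zero for every disc $B$, and $a$ is a function of $(h,\eta,\vartheta)$. Thus, for a.e.\ $z$,
\[
\arctan a(z)=\lim_m\EE[\arctan a_m(z)\mid h,\eta,\vartheta]=\lim_m\Psi_m\big(Z|_{I_m(z)},\ \bar\xi(\eta-z)|_{I_m(z)}\big).
\]
Here $\xi$ is viewed as a complex number, and the measurable maps $\Psi_m$ depend neither on $z$ nor on $\xi$.

By (Q1) and (Q2), the right side is determined by the germs at $z$ of two independent free fields, and by the tail of the binary digits of an independent uniform variable (the time of the visit to $z$ minus $\vartheta$, modulo $1$). The germ $\sigma$-field of a free field at a point is trivial, and by independence so is this joint tail. For $|z|\ne0,1$, the law of $(h(z+\xi\,\cdot),\bar\xi(\eta-z))$ near the origin is absolutely continuous with respect to one fixed law, that of a free field and an independent curve. Hence $a(z)$ equals a constant $\sigma$, the same for a.e.\ $z$ and all $\xi$. So a.s., for all blocks $I$ and all $\xi\in\mathbb Q^2$,
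\begin{equation}\label{sigma}
\Fc(I,\xi\cdot\eta)=\sigma|\xi|^2|\eta(I)|.
\end{equation}
The constant is finite, since $a\le\omega_\infty$. It is positive by \eqref{up} and \eqref{BV}.

\emph{Step 3: $\sigma$ does not depend on the subsequence.} Let $(\ve_j)$ give $\sigma$ and let $(\ve'_j)$ give $\sigma'$. By symmetry it suffices to show $\sigma'\le\sigma$. Fix $\theta>0$. Call a word on a block $J$ \emph{efficient} if some function $u^J$ on its inner vertices has energy at most $(\sigma+\theta)|\eta(J)|$ and is within $\theta\diam\eta(J)$ of $\operatorname{Re}\eta$, in the sense of Step~1. This notion is invariant under magnification.

Fix $I$ and $A>0$. We claim that at mesh $\ve_j$, with probability tending to one, \emph{all} words $\Phi(x,Z|_I)$ with $|x-Z(I)|\le A$ are efficient. There are boundedly many such $x$; enumerate them as functions of $Z(I)$ and consider one of them. It is independent of the bridge, and it takes any given value with probability $O(A^2/T)$, where $T$ is the number of letters of $I$. By the local limit theorem, the law of the resulting word is contiguous to the uniform one. By Lemma~\ref{regular}, its rescaled walk is within $o(1)$ of $Z$. So any limit law of $(Z|_I,F(I,\cdot,\cdot))$ for this word is absolutely continuous with respect to that of Step~2. In both cases, the conditional law of $\eta|_I$ given this pair is its conditional law given $Z|_I$. Therefore \eqref{sigma} holds for the new word as well, and the claim follows.

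Now take a large power of two $M$, a large $j$, and $T=1/(M\ve_j)$. Consider the blocks of $T$ letters at a mesh $\ve'\to0$ from the second sequence. Magnification with $m=M\ve'T$ turns the mesh into $\ve_j$. By Lemma~\ref{zoom} and the claim, all words $\Phi(x,Z|_J)$ with $|x-Z(J)|\le A$ on $J=J_T(z)$ are efficient, outside $\Pb$-measure $CM^{-c}+o_j(1)$. The actual word is among them if $|\delta_J|\le A$. Apply Lemma~\ref{typical}(a) to the irregularity of the ancestors $J_m$, and to the events $\zeta_{J_m}>cm\sqrt A$. Then \eqref{disc} shows that $\Pb(|\delta_J|>A)$ is small for large $A$ and $T$. Thus, for any $\theta$, we can choose $T$ so that $J_T(z)$ is efficient outside a set of arbitrarily small $\Pb$-measure, for all small $\ve'$.

Call a vertex \emph{deep} if it and all its neighbours are inner in one efficient block $J$. Let $\varphi$ be the distance to the set of points $z_y$ with $y$ not deep, and let $f=\operatorname{Re}z$. Put $u=\med(f-\varphi,u^J,f+\varphi)$ at the deep vertices of $J$, and $u=f$ elsewhere. Then $u\to f$ locally uniformly as $\ve'\to0$. Call an edge exceptional unless both its ends are deep and $u=u^J$ at both. Let $\Omega$ be the union of the sets $K_e$ over the exceptional edges. By \eqref{trunc},
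\[
\nu[u](\D_{1/4})\le(\sigma+\theta)\big(|\D_{1/4}|+o(1)\big)+4\int_{\Omega\cap\D_{1/2}}\omega .
\]

Suppose that $J_T(z)$ is efficient, that the event of Proposition~\ref{cover}(iv) occurs, and that $\theta<1/(3R)$. Then all vertices located in $B(z,d/(2R))$ are deep. At the ends of any edge with $z\in K_e$ we have $\varphi\ge\theta d$, so no truncation occurs there, and $z\notin\Omega$. Hence $\Pb(z\in\Omega)\le CR^{-c}$ for a suitable $T$. By Proposition~\ref{cover}(ii), the last integral has expectation at most $CR^{-c}$.

On the other hand, \eqref{lo} and \eqref{sigma} give $\liminf\nu[u](\D_{1/4})\ge\sigma'|\D_{1/4}|$. By Fatou's lemma, $\sigma'\le\sigma+\theta+CR^{-c}$. Let $\theta\to0$ and then $R\to\infty$.

\emph{Step 4: proof of (a) and (b).} This step is deterministic given \eqref{sigma}. A uniform bound on densities passes to the limit law, so \eqref{sigma} also holds for the laws in the last sentence of the proposition.

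Let $\psi\in C^1$, let $v_j\to\psi$ uniformly, and let $\nu'$ be a vague limit of $\nu[v_j]$. Apply \eqref{lo} and \eqref{sigma} to $v_j+\xi\cdot z-\psi$ on the blocks lying in a disc $B$. This gives
\[
(\sigma|\xi|^2|B|)^{1/2}\le\nu'(\overline B)^{1/2}+\sup_B|\nabla\psi-\xi|\,\Big(\int_B\omega_\infty\Big)^{1/2}.
\]
Shrinking $B$, we get $\nu'\ge\sigma|\nabla\psi|^2dz$.

In (a) we may assume that the measures $\nu[u_j]$ are bounded on $O$, with vague limit $\nu$. By Lemma~\ref{compact}, $u\in W^{1,1}_{\rm loc}$. So locally $u$ and $\nabla u$ coincide with some $\psi\in C^1$ and $\nabla\psi$ outside a set of arbitrarily small area. Choose $\delta_j\to0$, with $\delta_j\ge1/\log(1/\ve_j)$, so that the area of $\{|U_j-u|>\delta_j/2\}$ tends to zero locally. Put $v_j=\med(\psi-\delta_j,u_j,\psi+\delta_j)$.

By Proposition~\ref{cover}(i) and (iii), at most $\log^C(1/\ve_j)$ edges have $|du_j(e)|+\osc_{K_e}U_j>\delta_j/4$, and the sum of their $r_e^2$ tends to zero. Any other edge affected by the truncation has $|U_j-\psi|>\delta_j/2$ a.e.\ on $K_e$. Hence \eqref{trunc} yields
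\[
\sigma|\nabla\psi|^2dz\le\nu+C_\psi\mathbf 1_{\{u\ne\psi\}}\omega_\infty\,dz .
\]
Restrict this inequality to $\{u=\psi\}$ and exhaust $O$. This proves (a).

For (b), approximate $f$ in the Lipschitz norm by compactly supported piecewise affine functions with rational gradients. Fill the triangles, up to a small area, by finitely many sets $\eta(I)$. Join the functions from \eqref{up} by Lemma~\ref{glue}. A diagonal sequence satisfies $\limsup E[u_j]\le\sigma\int|\nabla f|^2$, and (a) gives the opposite inequality.
\end{proof}

\section{The asymptotic formula}

\subsection{Passage to the finite map}

Let $A_\theta$ be the set of edges of $\Mc_n$ with indices in $[\theta N,(1-\theta)N]$. Its complement is connected and contains the root. Extend the corresponding subword by independent letters, and couple the result with the cone at mesh $1/N$, using the conditional law given the word in Lemma~\ref{coupling}. We call this the \emph{$\theta$-picture}. By Observation~2, its law has density at most $C(\theta)$ with respect to the stationary one. The inner vertices and their edges are the same in the picture and in $\Mc_n$.

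In the limit $n\to\infty$, the surface $\eta([\theta,1-\theta])$ is a conformal copy of $\eta^\circ([\theta,1-\theta])$. The complement of the latter shrinks to a point as $\theta\to0$, and a point has zero capacity. So for fixed $\theta_1,\delta>0$ the following hold, with probability tending to one as $\theta\to0$:
\begin{itemize}
\item[(P1)] the connected set $\eta([\theta_1,1-\theta_1])$ lies in $O_\theta=\inte\eta([\theta,1-\theta])$;
\item[(P2)] some $f\in C_c^\infty(O_\theta)$ equals $1$ near this set and satisfies $\sigma\int|\nabla f|^2<\delta$.
\end{itemize}
By (P1) and Proposition~\ref{estimate}, Theorem~\ref{ThEst} holds for sets $A\subset A_{\theta_1}$, for each fixed $\theta_1$.

To reach the edges near the root, we encode the same triangulation a second time, choosing a new root and one of its $2^n$ walks uniformly and independently. The second encoding has the same law as the first. We mark its objects by primes.

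\begin{lem}\label{roots}
For every $\kappa>0$ there are $\theta,\theta'\in(0,\frac18)$ such that, for large $n$, the set $A_\theta\cup A'_{\theta'}$ contains all edges with probability at least $1-\kappa$.
\end{lem}

\begin{proof}
Take $\theta$ small and work in the $\theta$-picture of the first encoding. The index of the second root is uniform and independent of the first walk. Let $D$ be the disc of radius $\rho$ centred in its cell, and let $p$ be a large constant. We can fix $\rho,m,Y>0$ so that, with probability at least $1-\kappa/2$: $2D\subset O_\theta$; $\mu(D)\ge m$; $r_e\le N^{-c}$ on $\Ec_D$; and both $\|\omega\|_{L^p(2D)}$ and $\iint_{D\times D}|z-z'|^{-\beta}d\mu\,d\mu$ are at most $Y$.

Given $\delta>0$, apply (P2) and Proposition~\ref{homog}(b) to the second encoding. If $\theta'$ is small, then with probability at least $1-\kappa/2$ there is a function $u$ on $\Mc_n$ with
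\[
\bar u=0\ \text{ outside } A'_{\theta'},\qquad \bar u\ge\tfrac12\ \text{ on } A'_{m/5},\qquad E[u]\le\delta .
\]

Suppose that both events occur and that the complements of $A_\theta$ and $A'_{\theta'}$ meet. The second complement is connected. So it contains a chain of edges whose cells lead from the centre of $D$ to its boundary, in steps of length at most $N^{-c}$. Among these choose $q\asymp\rho N^c$ cells in $D$, the $i$-th one at distance $(10i+O(1))N^{-c}$ from the centre. Let $\pi_1$ be the normalized restriction of $\mu$ to their union. Using Jensen's inequality within each cell, we get
\[
\iint|z-z'|^{-4/p}d\pi_1d\pi_1\le C(\rho)+q^{-1}(N^2Y)^{4/(p\beta)},
\]
which is bounded if $p$ is large. Let $\pi_2$ be the normalized restriction of $\mu$ to the part of $D$ covered by the cells of $A'_{m/5}$. This part has mass at least $m/2$, so the same integral is bounded for $\pi_2$.

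Now $U=0$ holds $\pi_1$-a.e., and $U\ge\frac12$ holds $\pi_2$-a.e. Applying \eqref{poinc} to both measures gives $\frac12\le C(\rho,m,Y)\sqrt\delta$. This is false if $\delta$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThEst}]
On the event of Lemma~\ref{roots}, every set $A$ is the union of a subset of $A_\theta$ and a subset of $A'_{\theta'}$. The estimate is known for each of them, and \eqref{sub} combines the two.
\end{proof}

\subsection{Asymptotics for a subword}

Let $\mathcal D_I(\tau)$ be the largest dimension of a subspace of $C_c^\infty(\inte\eta(I))$ whose nonzero elements satisfy $\sigma\int|\nabla f|^2<\tau\int f^2d\mu$. This quantity is superadditive in $I$. It is also stationary and ergodic, being a function of the increments of $Z$. By scale invariance, $\mathcal D_{[0,1]}(\tau)$ has the law of $\mathcal D_{[0,\tau]}(1)$. Kingman's theorem therefore gives a constant $c_*\in(0,\infty]$ such that
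\begin{equation}\label{king}
\mathcal D_{[0,1]}(\tau)/\tau\to c_*\quad\text{in probability as }\tau\to\infty .
\end{equation}

\begin{lem}\label{block}
The constant $c_*$ is finite. For every $\theta>0$ there is $\tau$ such that, for all large $s$, a uniform word of length $\ell=\lceil\tau s\rceil$ has the following two properties with probability at least $1-\theta$.

\textup{(i)} There is a space of dimension at least $(c_*-\theta)\tau$, consisting of functions supported on inner vertices, on which $\sum_e\bar u(e)^2>sE[u]$ for $u\ne0$.

\textup{(ii)} There is a set $A$ of at least $(1-\theta)\ell$ edges with inner ends such that $\nb(s,A)\le(c_*+\theta)\tau$, where the energy is counted over edges with inner ends.
\end{lem}

\begin{proof}
Use mesh $1/\ell$, and pass to a subsequence as in Proposition~\ref{homog}. Let $O=\inte\eta([0,1])$.

Take a basis of a space realizing $\mathcal D_{[0,1]}(\tau)$, and apply Proposition~\ref{homog}(b) to each of its elements. By part (a) and the parallelogram identity, the mutual energies converge as well. So the inequality in (i) holds, for large $s$, on a space of dimension $\mathcal D_{[0,1]}(\tau)$. By Proposition~\ref{estimate}, the variables $\mathcal D_{[0,1]}(\tau)/(1+\tau)$ are then tight. Hence $c_*<\infty$, and \eqref{king} gives (i).

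For (ii), choose $\varphi\in C_c^\infty(O)$, with $0\le\varphi\le1$, equal to $1$ on an open set of $\mu$-measure above $1-\theta$. Let $A$ consist of the edges whose cells lie in this set. Choose an open set $O'$ with $\operatorname{supp}\varphi\subset O'\Subset O$, having finitely many components, each of them Lipschitz and meeting $\{\varphi>0\}$. Let $\kappa>0$. By Rellich's theorem,
\[
\int|\nabla(\varphi u)|^2\le(1+\kappa)\int_{O'}|\nabla u|^2
\]
on a subspace of $H^1(O')$ of finite codimension $q$, which does not depend on $\tau$.

Suppose that $\nb(s,A)\ge d$ along a subsequence. Then $\nu[u](O')<(\ell/s)\int\varphi^2U^2d\mu$ on a space of dimension $d$. Take a basis of it that is orthonormal for $\int\varphi^2U^2d\mu$. Its energies are bounded. The normalization bounds the constants subtracted in Lemma~\ref{compact}. By that lemma and Proposition~\ref{homog}(a), the basis converges along a subsequence to an orthonormal system in $L^2(\varphi^2\mu)$, on whose span $\sigma\int_{O'}|\nabla u|^2\le\tau\int\varphi^2u^2d\mu$. Multiplying by $\varphi$, we get
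\[
d\le q+\mathcal D_{[0,1]}\big((1+2\kappa)\tau\big).
\]
Now take $\kappa$ small and $\tau$ large, and use \eqref{king}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{ThAs}]
Let $s=s_n\to\infty$ with $s/N\to0$. Fix $\theta$, and take $\tau,\ell$ from Lemma~\ref{block}. Cut the word on $[\theta N,(1-\theta)N]$ into subwords of length $\ell$; their number tends to infinity. By the law of large numbers and Observation~2, with probability tending to one, a fraction at least $1-2\theta$ of them have properties (i) and (ii).

Different subwords involve disjoint sets of edges. Adding the spaces from (i), we get
\[
\nb(s)\ge(1-C\theta)(c_*-\theta)N/s .
\]
The union $A$ of the sets from (ii) satisfies $\nb(s,A)\le(c_*+\theta)N/s$, and its complement has at most $C\theta N$ edges. By \eqref{sub} and Theorem~\ref{ThEst}, for any $\delta>0$,
\[
\nb((1+\delta)s)\le(c_*+\theta)\frac Ns+Y\Big(1+\frac{(C\theta)^{1/4}N}{\delta s}\Big),
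\]
where $Y$ is tight uniformly in all the parameters. Let $n\to\infty$, then $\theta\to0$, and then $\delta\to0$. This shows that $s\,\nb(s)/N\to c_*$ in probability. By \eqref{count}, with $\mathbf c=6c_*$,
\begin{equation}\label{weyl}
\frac{\#\{k:\lambda_k<\lambda\}}{n\lambda}\to\mathbf c\quad\text{in probability, whenever }\lambda\to0,\ n\lambda\to\infty .
\end{equation}
This is equivalent to the first claim.

For the second claim it suffices to consider sequences with $k/n$ bounded below or with $k$ bounded. In the first case, $\lambda_k\le2$, and \eqref{weyl} prevents $\lambda_k$ from tending to zero with positive probability. In the second case, \eqref{weyl} prevents $n\lambda_k$ from tending to infinity with positive probability. It remains to bound $n\lambda_1$ from below.

Fix $\theta_1$. By (P1), with high probability the set $\eta([\theta_1,1-\theta_1])$ is covered by a connected family of boundedly many discs lying well inside $O_\theta$, with overlaps of mass bounded below. Applying \eqref{poinc} to each disc, we find a constant $u_0$ with
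\[
\frac1N\sum_{e\in A_{\theta_1}}(\bar u(e)-u_0)^2\le YE[u],
\]
where $Y$ is tight and does not depend on $u$. The same holds for the second encoding. On the event of Lemma~\ref{roots}, the two sets cover all edges and share at least $N/2$ of them. So the inequality extends to the set of all edges, with $Y$ multiplied by a constant. An eigenfunction for $\lambda_1$ has $\sum_e\bar u(e)=0$. Hence $1/(n\lambda_1)$ is tight.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorU}]
Write $\operatorname{Tr}P^t=\sum_e\sum_{x\in e}P^t(x,x)/\deg x$. Each term is bounded. Outside a small probability, it is determined by boundedly many letters around the index of $e$. By the ergodic theorem and Observation~2, $n^{-1}\operatorname{Tr}P^t$ converges in probability to a constant, which must be $\EE P^t(o,o)$. So the empirical distribution of the $\lambda_k$ converges in probability to $\mathfrak N$. Given continuity points $\lambda^{(j)}\to0$ of $\mathfrak N$, apply \eqref{weyl} with $n_j$ growing fast enough. This gives $\mathfrak N(\lambda)\sim\mathbf c\lambda$.

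Summing the inequality $(x+y)^2+(y+z)^2+(z+x)^2\ge x^2+y^2+z^2$ over the faces shows that $P\ge-\frac12$. Hence only a neighbourhood of $\lambda=0$ contributes to the leading term of $\EE P^t(o,o)=\int(1-\lambda)^t\,d\mathfrak N(\lambda)$, and this term is $\mathbf c/t$.
\end{proof}

\end{document}
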